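\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ca}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}

\title{A Converse to Ozawa's Solidity Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a countable group $G$ is bi-exact if and only if the matrix algebras over $L(G)$ are solid with constants independent of their size, and if and only if its measure preserving crossed products are solid in a uniform sense. Exactness of $G$ is not assumed. For exact semihyperbolic groups no uniformity is needed, and bi-exactness is equivalent to not having $\F_2\times\Z$ as a measure equivalence subgroup. A generalized wreath product shows that uniformity cannot be dropped in general.
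\end{abstract}

\maketitle

\section{Introduction}

A countable group $G$ has \emph{property (S)} if some map $\mu:G\to\Prob(G)$ satisfies
\begin{equation}
\lim_{g\to\infty}\|\mu(kgh)-k\mu(g)\|_1=0\qquad\text{for all }k,h\in G.
\end{equation}
It is \emph{bi-exact} if it has property (S) and is exact.

Ozawa proved that if $G$ is bi-exact then $L(G)$ is solid, meaning that its diffuse subalgebras have amenable relative commutants \cite{Oz04}. He also proved that for every probability measure preserving (p.m.p.) action $G\ca X$, the algebra $N=L^\infty(X)\rtimes G$ is \emph{solid relative to} $A=L^\infty(X)$ \cite{Oz06}. This means that $P'\cap N$ is amenable whenever $P\subset N$ contains unitaries $w_n$ with $\|E_A(w_nu_g^*)\|_2\to0$ for all $g\in G$, that is, whenever $P\not\prec_NA$ in the sense of \cite{Po06}. These theorems are a main reason to look for new bi-exact groups, such as the wreath-like products recently treated by Chifan and Yang \cite{CY26}.

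Bi-exactness is invariant under measure equivalence \cite{Sa09} and under W$^*$-equivalence \cite{DP23}, so it is natural to ask whether it can be recovered from solidity; see \cite[Section 4.1]{Pe26}. Wang has shown that solidity of $L(G)$ is not enough. It does not imply that $G$ is exact, and for exact groups it does not imply property (S) \cite{Wa26}. We show that the converse becomes true, for all countable groups, once solidity is required to hold uniformly in the coefficients.

Let $(P,\tau)$ be a tracial von Neumann algebra, and give $\M_d=M_d(\mathbb C)$ its normalized trace. We regard $L^2(\M_d)\otimes L^2(P)\otimes L^2(P)$ as a bimodule over $\M_d\otimes P$ by
\[
(a\otimes x)(\xi\otimes\eta\otimes\zeta)(b\otimes y)=a\xi b\otimes x\eta\otimes\zeta y .
\]
We call $P$ \emph{completely solid} if for every finite dimensional subspace $E\subset P$, every $m\in\mathbb N$ and every $\eps>0$, there are a finite dimensional subspace $F\subset L^2(P)$ and $\delta>0$ such that the following holds for all $d$.
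\begin{quote}
If unitaries $u_1,\dots,u_m\in\M_d\otimes E$ commute with a unitary $w\in\M_d\otimes P$ satisfying $\|(1\otimes p_F)w\|_2<\delta$, then there is a unit vector $\xi\in L^2(\M_d)\otimes F\otimes F$ with $\|u_i\xi-\xi u_i\|<\eps$ for all $i$.
\end{quote}
Here $p_F$ is the orthogonal projection onto $F$. For $d=1$, the hypothesis says that $w$ is weakly close to $0$, and the conclusion is the F\o lner condition from Connes' characterization of amenability \cite{Co76}.

Throughout, $\omega$ is a free ultrafilter on $\mathbb N$. Our main result is the following.

\begin{maintheorem}\label{A}
For a countable group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is bi-exact.
\item $L(G)$ is completely solid.
\item For every p.m.p.\ action $G\ca X$, with $A=L^\infty(X)$, every projection $p\in A^\omega\rtimes G$, and every von Neumann subalgebra $Q\subset p(A^\omega\rtimes G)p$ with no amenable direct summand, we have
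\[
Q'\cap p(A\rtimes G)^\omega p\subset A^\omega\rtimes G.
\]
\end{enumerate}
\end{maintheorem}

The implications starting from (1) are proved by Ozawa's method. For $Q$ contained in $A\rtimes G$, the conclusion in (3) is due to Houdayer and Isono \cite{HI16}. The substance of the theorem lies in the two converses, which derive both exactness and the boundary map $\mu$ from a statement about relative commutants.

For groups of nonpositive curvature we obtain a converse to the crossed product theorem in its original form. Recall that $\Delta$ is a \emph{measure equivalence subgroup} of $G$ if the two groups have commuting, free, measure preserving actions on a nonzero standard $\sigma$-finite measure space, both with a fundamental domain, that of $G$ having finite measure. A group with $\F_2\times\Z$ as a measure equivalence subgroup is not bi-exact \cite{Sa09}, and this is how higher rank lattices are excluded. We show that there is no other obstruction among exact groups that are semihyperbolic in the sense of \cite{AB95}. This class includes all exact CAT(0) groups.

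\begin{maintheorem}\label{B}
For an exact semihyperbolic group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is bi-exact.
\item $L^\infty(X)\rtimes G$ is solid relative to $L^\infty(X)$ for every free ergodic p.m.p.\ action $G\ca X$.
\item $\F_2\times\Z$ is not a measure equivalence subgroup of $G$.
\end{enumerate}
\end{maintheorem}

The equivalence of (1) and (3) is an analogue for bi-exactness of the Gaboriau--Lyons characterization of amenability \cite{GL09}. Our last result shows that Theorem \ref{B} does not extend to all exact groups, so some uniformity is necessary in Theorem \ref{A}.

\begin{maintheorem}\label{C}
Let $\F$ be a free group of finite rank, let $H<\F$ be malnormal, and put $G=(\Z/2\Z)^{(\F/H)}\rtimes\F$. Then $L^\infty(X)\rtimes G$ is solid relative to $L^\infty(X)$ for every p.m.p.\ action $G\ca X$. Consequently, there is a finitely generated exact group that satisfies (2) and (3) of Theorem \ref{B} and is not bi-exact.
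\end{maintheorem}

These groups come from \cite[Theorem 1.1]{Wa26}, where it is shown that for suitable $H$ the group $G$ is not bi-exact although $L(G)$ is solid. The solidity statement there is the case of Theorem \ref{C} in which $X$ is a point.

All three converse implications rest on one construction. When bi-exactness fails, we find pairs of uniformly nonamenable graphs which run parallel to each other in $G$ at an arbitrarily large distance. We call them ladders. They are obtained from a duality argument modeled on Elek's proof that uniform local amenability implies property A \cite{El21}, a theorem which Wang applied to Schreier graphs in \cite{Wa26}. A ladder can be read directly as a family of matrices over $L(G)$. To obtain p.m.p.\ actions, we thin it by a tree-indexed Markov chain \cite{BP94} and scatter copies of the result over $G$ by a Poisson process. In a semihyperbolic group the space between the two sides of a ladder can be filled in, which gives a random copy of $\F_2\times\Z$ in the spirit of \cite{Mo06}. The proof of Theorem \ref{C} is independent of this and uses Popa's spectral gap argument \cite{Po08}, as in \cite{CI10}.

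\section{Proof of the Main Result}

We fix finite symmetric sets $e\in R_1\subset R_2\subset\cdots$ with union $G$. We will use the following known facts.

\begin{enumerate}
\item[(F1)] $G$ is exact if and only if for all finite $K\subset G$ and $\eps>0$ there are a finite $R\subset G$ and $\mu:G\to\Prob(R)$ with $\|\mu(kg)-k\mu(g)\|_1\le\eps$ for all $k\in K$ and $g\in G$ \cite[Section 5.1]{BO08}.
\item[(F2)] If $G$ is bi-exact, then the action of $G\times G$ on $\beta G\setminus G$ induced by $(k,h)\cdot g=kgh^{-1}$ is topologically amenable \cite[Proposition 15.2.3]{BO08}.
\item[(F3)] Exact C$^*$-algebras are locally reflexive \cite[Chapter 9]{BO08}, which has the following consequence. Let $\mathcal A$ be exact, let $\mathcal A\to M$ be a $*$-homomorphism with weakly dense range in a von Neumann algebra, and let $\mathcal D$ be a C$^*$-algebra. If a representation of $M\odot\mathcal D$ is normal on $M$ and min-continuous on $\mathcal A\odot\mathcal D$, then it is min-continuous.
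\item[(F4)] A von Neumann algebra $Q$ with a faithful normal trace $\tau$ is amenable if and only if $a\otimes b^\op\mapsto\tau(ab)$ is min-continuous on $Q\odot Q^\op$ \cite{Co76}.
\end{enumerate}

We begin by expressing the failure of bi-exactness as an isoperimetric inequality. Let $S\subset G\times G$ be finite and let $R\subset G$ be nonempty. An \emph{edge} of a finite set $Y\subset G$ is a pair $\alpha=(s,y)\in S\times Y$ with $s\cdot y\in Y$, and its endpoints are $y$ and $s\cdot y$. We write $E(Y)$ for the set of edges. For $f:Y\to\ell^1(R)_+$ and $\alpha=((k,h),y)\in E(Y)$, put
\[
\partial f(\alpha)=\|f(kyh^{-1})-kf(y)\|_1 .
\]
For $Y\neq\emptyset$, define
\[
\iota_{S,R}(Y)=\inf_{f\ne0}\ \frac{\sum_{\alpha\in E(Y)}\partial f(\alpha)}{\sum_{y\in Y}\|f(y)\|_1}.
\]
The first lemma turns estimates that hold on average into estimates on every edge. It is an equivariant version of the main result of \cite{El21}.

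\begin{lemma}\label{duality}
For every $\eps>0$ there is $\eta>0$, depending only on $\eps$ and $|S|$, with the following property. If $Y\subset G$ is finite and $\iota_{S,R}(Y')<\eta$ for all nonempty $Y'\subset Y$, then there is $\mu:Y\to\Prob(R)$ with $\partial\mu(\alpha)<\eps$ for all $\alpha\in E(Y)$.
\end{lemma}

\begin{proof}
\emph{Step 1. For every $Z\subset Y$ there is $\mu:Z\to\Prob(R)$ with $\sum_{E(Z)}\partial\mu\le4\eta|Z|$.}

We argue by induction on $|Z|$, the empty set being trivial. Choose $f$ witnessing $\iota_{S,R}(Z)<\eta$. Put $a(y)=\|f(y)\|_1$, and let $\hat f=f/a$ where $a>0$. For $t>0$ let $Z_t=\{a>t\}$, and let $b_t$ be the number of edges of $Z$ joining $Z_t$ to $Z\setminus Z_t$.

If $\alpha$ has endpoints $y,y'$, then $|a(y)-a(y')|\le\partial f(\alpha)$. If both values are positive, we also have $\min\{a(y),a(y')\}\,\partial\hat f(\alpha)\le2\partial f(\alpha)$. Hence
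\[
\int_0^\infty\Big(\sum_{E(Z_t)}\partial\hat f+2b_t\Big)dt\le4\sum_{E(Z)}\partial f<4\eta\int_0^\infty|Z_t|\,dt .
\]
So for some $t$ the set $Z_t$ is nonempty and the integrand on the left is at most $4\eta|Z_t|$. Take $\mu=\hat f$ on $Z_t$, and use the induction hypothesis on $Z\setminus Z_t$. Each of the $b_t$ remaining edges contributes at most $2$.

\emph{Step 2. If $\eta$ is small enough, then for every $\nu\in\Prob(E(Y))$ there is $\mu:Y\to\Prob(R)$ with $\sum_\alpha\nu(\alpha)\partial\mu(\alpha)<\eps$.}

Let $q(y)$ be the total mass of the edges having $y$ as an endpoint, so that $\sum_yq(y)\le2$. Fix an integer $N\ge2$, and put $l(y)=\lfloor\log_Nq(y)\rfloor$ when $q(y)>0$. Choose $r$ such that the points with $l(y)\equiv r\pmod N$ have total $q$-weight at most $2/N$. The other points with $q(y)>0$ fall into the blocks
\[
Y_j=\{y: r+jN<l(y)<r+(j+1)N\},\qquad j\in\Z .
\]
Define $\mu$ on each block by Step 1, and arbitrarily elsewhere.

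Within a block, $q$ varies by a factor of at most $N^N$. So the edges of $Y_j$ contribute at most $4\eta|Y_j|\max_{Y_j}q\le4\eta N^N\sum_{Y_j}q$. If $\alpha$ joins $y\in Y_j$ to $y'\in Y_{j'}$ with $j<j'$, then $\nu(\alpha)\le q(y)\le q(y')/N$. Each point lies on at most $2|S|$ edges, so these edges have total mass at most $4|S|/N$. All remaining edges have total mass at most $2/N$. Therefore
\[
\sum_\alpha\nu(\alpha)\partial\mu(\alpha)\le8\eta N^N+\frac{8|S|+4}{N}.
\]
This is less than $\eps$ if we first choose $N$ large and then $\eta$ small.

\emph{Step 3.} The vectors in $\mathbb R^{E(Y)}$ that dominate $\partial\mu$ for some $\mu:Y\to\Prob(R)$ form a convex set. If it were disjoint from $(-\infty,\eps)^{E(Y)}$, a separating functional would give a probability measure $\nu$ contradicting Step 2.
\end{proof}

In the next proof, the averaging over shells is borrowed from \cite[Lemma 2.2]{CY26}.

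\begin{lemma}\label{isoperimetric}
\begin{enumerate}
\item[(a)] If $G$ is not exact, there are a finite symmetric set $K\ni e$, a number $\eta>0$ and nonempty finite sets $Y_n\subset G$ with $\iota_{K\times\{e\},R_n}(Y_n)\ge\eta$ for all $n$.
\item[(b)] If $G$ does not have property (S), there are a finite symmetric set $K\ni e$, a number $\eta>0$ and nonempty finite sets $Y_n\subset G\setminus R_n$ with $\iota_{K\times K,G}(Y_n)\ge\eta$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose the conclusion fails, and fix $K$ and $\eps$. By Lemma \ref{duality}, there is $n$ such that every finite $Y\subset G$ carries a map $\mu:Y\to\Prob(R_n)$ with $\|\mu(ky)-k\mu(y)\|_1<\eps$ whenever $k\in K$ and $y,ky\in Y$. Since $\Prob(R_n)$ is compact, we can take a pointwise cluster point as $Y$ increases to $G$. By (F1), $G$ is exact.

(b) Suppose the conclusion fails, and fix $K$ and $\eps$. By Lemma \ref{duality}, there is a finite set $D$ such that every finite $Y\subset G\setminus D$ carries a map into $\Prob(G)$ with error less than $\eps$ on each edge.

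Choose a function $r:G\to\mathbb N$ with finite sublevel sets such that $|r(s\cdot g)-r(g)|\le1$ for $s\in K\times K$, as in \cite[Lemma 2.5]{CY26}. Let $\mu_j$ be the map attached to $\{g\notin D:r(g)\le j\}$. Fix $N>2/\eps$ and put
\[
\mu(g)=\frac1N\sum_{j=r(g)+1}^{r(g)+N}\mu_j(g)\qquad(g\notin D),
\]
defining $\mu$ arbitrarily on $D$. For $k,h\in K$ and $g\notin KDK$ we get $\|\mu(kgh)-k\mu(g)\|_1\le\eps+2/N<2\eps$. By the diagonalization lemma \cite[Lemma 2.1]{CY26}, the existence of such a map for every $K$ and $\eps$ implies property (S).
\end{proof}

We now introduce the main object of the proof. A \emph{ladder of degree $m$} over $G$ consists of the following data:
\begin{itemize}
\item a standard $\sigma$-finite measure space $(W,\nu)$ with a measure preserving right action of $G$;
\item a measurable map $\pi:W\to G$ with $\pi(zg)=\pi(z)g$, such that $W_e=\pi^{-1}(e)$ has measure $1$;
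\item measure preserving $G$-equivariant involutions $c_0,c_1,\dots,c_m$ of $W$, possibly with fixed points, such that $c_0$ commutes with every $c_i$.
\end{itemize}
The elements $\pi(c_iz)\pi(z)^{-1}$ with $i\ge1$ are the \emph{steps} of the ladder, and the elements $\pi(c_0z)\pi(z)^{-1}$ are its \emph{rungs}. The ladder is \emph{finite} if $W_e$ is a finite set with the uniform measure.

We write $\Gamma$ for the group generated by $c_0,\dots,c_m$. On $L^2(W)$ we consider the self-adjoint Markov operator $T=\frac1m\sum_{i=1}^mc_i$ and, for $R\subset G$, the projection $P_R$ onto $L^2(\pi^{-1}(R))$.

\begin{prop}\label{ladders}
Assume that $G$ is not bi-exact. Then there are $m\in\mathbb N$, a finite set $K\subset G$, a number $\rho<1$ and finite ladders $W_n$ of degree $m$, with steps in $K$ and rungs outside $R_n$, such that one of the following holds.
\begin{enumerate}
\item[(a)] The map $\pi$ is injective on every $\Gamma$-orbit of every $W_n$, and for each finite $R\subset G$ we have $\|P_RT_nP_R\|\le\rho$ for all large $n$.
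\item[(b)] $\|T_n\|\le\rho$ for all $n$.
\end{enumerate}
If $G$ does not have property (S), then (b) can be arranged.
\end{prop}

\begin{proof}
The operators in question are symmetric with nonnegative entries, so their norms can be computed on nonnegative vectors. For a nonnegative unit vector $\varphi$, put $\theta=2\sqrt{2m(1-\langle T\varphi,\varphi\rangle)}$. Then
\begin{equation}\label{theta}
\|c_i\varphi^2-\varphi^2\|_1\le2\|c_i\varphi-\varphi\|_2\le\theta\qquad(1\le i\le m).
\end{equation}
In each case it is enough to bound $\theta$ from below independently of $n$.

\emph{Suppose that $G$ does not have property (S).} Take $K$, $\eta$ and $Y=Y_n$ from Lemma \ref{isoperimetric}(b). Put $m=|K|^2$ and $Z=Y\times\{0,1\}\times G$. For $s=(k,h)\in K\times K$, let $c_s$ be the involution of $Z$ that exchanges
\[
(y,0,g)\longleftrightarrow(kyh^{-1},1,kg)\qquad\text{whenever }y,\,kyh^{-1}\in Y,
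\]
and fixes all other points.

Let $W_n$ be the disjoint union of two copies of $Z$, exchanged by $c_0$, with $G$ acting on the last coordinate. Define $\pi(y,i,g)=g$ on the first copy and $\pi(y,i,g)=y^{-1}g$ on the second. Since $(kyh^{-1})^{-1}kg=hy^{-1}g$, all steps lie in $K$. The rungs are the elements $y^{\pm1}$ with $y\in Y$, and these lie outside $R_n$.

Let $\varphi\in\ell^2(Z)$ be a nonnegative unit vector, and put $f_i(y)=\varphi(y,i,\cdot)^2\in\ell^1(G)_+$. Applying \eqref{theta} with $s=(e,e)$ gives $\sum_y\|f_0(y)-f_1(y)\|_1\le\theta$, so $\sum_y\|f_0(y)\|_1\ge(1-\theta)/2$. Applying it with every $s$ then gives $\sum_{E(Y)}\partial f_0\le2m\theta$. Hence $\eta(1-\theta)\le4m\theta$, that is, $\theta\ge\eta/(4m+\eta)$. This proves (b).

\emph{Suppose that $G$ is not exact.} Take $K$, $\eta$ and $Y=Y_n$ from Lemma \ref{isoperimetric}(a). Join two distinct points $y,y'\in Y$ if $y'y^{-1}\in K$. Partition the edges of this graph into $m=2|K|$ matchings, and regard them as involutions $c_1,\dots,c_m$ of $Y$.

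Since $G$ is infinite, there is $t\in G$ with $Y\cap Yt=\emptyset$ and $yty^{-1}\notin R_n$ for all $y\in Y$. Put $c_i(yt)=c_i(y)t$, and let $c_0$ exchange $y$ and $yt$. Define $W_n=(Y\sqcup Yt)\times G$ and $\pi(y,g)=yg$, with the involutions acting on the first coordinate and $G$ on the second. The steps lie in $K$, the rungs are the elements $yt^{\pm1}y^{-1}$, and $\pi$ is injective on $\Gamma$-orbits.

The space $\ell^2(W_n)$ is a direct sum of $T$-invariant copies of $\ell^2(Y)$. On each copy, $P_R$ is the projection onto $\ell^2(U)$ for a set $U\subset Y$ with $UU^{-1}\subset RR^{-1}$. Assume that $RR^{-1}\subset R_n$. Given a nonnegative unit vector $\varphi\in\ell^2(U)$ and a point $y_0\in U$, the function $f(y)=\varphi(y)^2\delta_{yy_0^{-1}}$ takes values in $\ell^1(R_n)_+$. Therefore
\[
\eta\le\sum_{E(Y)}\partial f=\sum_{i=1}^m\|c_i\varphi^2-\varphi^2\|_1\le m\theta ,
\]
which proves (a).
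\end{proof}

In case (b), the map $\pi$ may be far from injective on orbits. We correct this by passing to a sparse random tree. Let $\Lambda=\Z/2\Z*\Z/2\Z*\Z/2\Z$, with generators $a_1,a_2,a_3$, and consider its Cayley tree, with edges $\{\lambda,a_i\lambda\}$.

Let $W$ be a finite ladder and let $t\in\mathbb N$. We put a measure on the space of maps $\phi:\Lambda\to W$ by giving $\phi(1)$ the distribution $\nu$ and applying the Markov kernel $T^t$ independently along each edge, moving away from $1$. Let $W^{(t)}$ be the product of this space with the probability space $[0,1]^\Lambda$.

We let $G$ and $c_0$ act pointwise on $\phi$, and we let $c_1,c_2,c_3$ act on both factors by right translation by $a_1,a_2,a_3$. These maps preserve the measure, because $T$ is symmetric and commutes with $G$ and $c_0$. Together with the map $\phi\mapsto\pi(\phi(1))$, they make $W^{(t)}$ a ladder of degree $3$ on which $\Lambda$ acts essentially freely. Its rungs are rungs of $W$, and almost all of its steps are products of $t$ steps of $W$. If $D,D'\subset W$ have measure $1$, then
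\begin{equation}\label{collision}
\text{the set }\{\phi(1)\in D,\ \phi(\lambda)\in D'\}\text{ has measure }\langle T^{t|\lambda|}1_{D'},1_D\rangle\le\|T\|^{t|\lambda|}.
\end{equation}

The next proposition turns ladders with few collisions into a p.m.p.\ action.

\begin{prop}\label{poisson}
Let $K\subset G$ be finite, let $0<\rho<1$, and let $0<\delta<(1-\rho)/8$. Suppose that $W_n$ are ladders of degree $m$, with steps in $K$ and rungs outside $R_n$, and that the following hold for $W=W_n$.
\begin{enumerate}
\item[(i)] $\int_{W_e}(|\Gamma z\cap W_e|-1)\,d\nu(z)\le\delta$.
\item[(ii)] For each $r\in\mathbb N$ and all large $n$,
\[
\sum_{i_1,\dots,i_r=1}^m\nu\{z\in W_e:c_{i_1}\cdots c_{i_r}z=z\}\le(m\rho)^r .
\]
\end{enumerate}
Then condition (3) of Theorem \ref{A} fails.
\end{prop}

\begin{proof}
Fix $W=W_n$. Replacing it by $W\times[0,1]$, we may assume that $\nu$ has no atoms. By (i), almost every $\Gamma$-orbit meets every fiber of $\pi$ in a finite set. So the orbit relation has a measurable transversal. Restricting $\nu$ to it gives a measure $\bar\nu$ on $W/\Gamma$. This measure does not depend on the transversal, and is therefore $G$-invariant.

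Let $X^{(n)}$ be the probability space of the Poisson process on $W/\Gamma$ with intensity $\delta\bar\nu$. We view its points as $\Gamma$-invariant subsets $x\subset W$, and let $G$ act by $g\cdot x=xg^{-1}$. The Mecke formula \cite[Theorem 4.1]{LP17} gives
\begin{equation}\label{mecke}
\mathbb E\sum_{z\in x}f(z,x)=\delta\int_W\mathbb E\,f(z,x\cup\Gamma z)\,d\nu(z)
\end{equation}
for measurable $f\ge0$. In particular, $x$ meets a given fiber of $\pi$ with probability at most $\delta$.

Call $z\in x$ \emph{isolated} if it is the only point of $x$ in its fiber, and \emph{good} if both $z$ and $c_0z$ are isolated. Let $X_0$ be the set of those $x$ that have a good point $z(x)$ in $W_e$. For $1\le i\le m$, let $X_i\subset X_0$ be the set where $c_iz(x)$ is also good.

For $\gamma\in\Gamma$, the map $z\mapsto(\gamma z)\pi(\gamma z)^{-1}$ preserves the measure on $W_e$. So if $z\in W_e$ and $x$ are chosen independently, then by (i) the point $\gamma z$ fails to be isolated in $x\cup\Gamma z$ with probability at most $2\delta$. Now \eqref{mecke} yields
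\begin{equation}\label{domains}
\delta(1-8\delta)\le\mathbb P(X_i)\le\mathbb P(X_0)\le\delta .
\end{equation}

For $0\le i\le m$ and $x\in X_i$, put $g_i(x)=\pi(c_iz(x))$. Then $x'=g_i(x)\cdot x$ belongs to $X_i$, with $z(x')=(c_iz(x))g_i(x)^{-1}$ and $g_i(x')=g_i(x)^{-1}$. Hence
\[
v_i=\sum_{g\in G}u_g1_{\{x\in X_i\,:\,g_i(x)=g\}}\in L^\infty(X^{(n)})\rtimes G
\]
is self-adjoint and $v_i^2=1_{X_i}$. Since $c_0$ commutes with $c_i$ and preserves goodness, $v_0$ commutes with $v_i$.

On its domain, the product $v_{i_1}\cdots v_{i_r}$ is implemented by the group element $\pi(c_{i_1}\cdots c_{i_r}z(x))$. As $z(x)$ is isolated, this element is trivial only if $c_{i_1}\cdots c_{i_r}$ fixes $z(x)$. Thus
\begin{equation}\label{words}
0\le\tau(v_{i_1}\cdots v_{i_r})\le\delta\,\nu\{z\in W_e:c_{i_1}\cdots c_{i_r}z=z\}.
\end{equation}

Now let $X=\prod_nX^{(n)}$ with the diagonal action, and let $A=L^\infty(X)$. From here on, $v_i$ denotes the element of $(A\rtimes G)^\omega$ given by the sequence just constructed. The conditions on steps and rungs show that $v_1,\dots,v_m\in A^\omega\rtimes G$, while $v_0$ is orthogonal to $A^\omega\rtimes G$. Put $p=v_0^2\in A^\omega$ and $\tau_p=\tau/\tau(p)$, and let $Q$ be the von Neumann algebra with unit $p$ generated by $v_1,\dots,v_m$.

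We claim that $Q$ is not amenable. Let $h=\sum_{i=1}^mv_i\otimes v_i^\op$. By (ii), \eqref{domains} and \eqref{words},
\[
(\tau_p\otimes\tau_p)(h^r)=\sum_{i_1,\dots,i_r}\tau_p(v_{i_1}\cdots v_{i_r})^2\le\frac{(m\rho)^r}{1-8\delta}
\]
for all $r$. Hence $\|h\|_{\min}\le m\rho$. On the other hand, $\sum_{i=1}^m\tau_p(v_i^2)\ge m(1-8\delta)>m\rho$. The claim follows from (F4).

Choose a nonzero central projection $q\in Q$ such that $Qq$ has no amenable direct summand. Then $v_0q$ is a nonzero element of $(Qq)'\cap q(A\rtimes G)^\omega q$ that is orthogonal to $A^\omega\rtimes G$.
\end{proof}

The remaining ingredient is the argument of \cite{Oz04,Oz06}, carried out with coefficients in an ultraproduct.

\begin{prop}\label{forward}
If $G$ is bi-exact, then conditions (2) and (3) of Theorem \ref{A} hold.
\end{prop}

\begin{proof}
We may assume that $G$ is infinite. Consider trace preserving actions $G\ca B_n$, and put
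\[
M=\Big(\prod\nolimits_\omega B_n\Big)\rtimes G\ \subset\ \mathcal M=\prod\nolimits_\omega(B_n\rtimes G),\qquad H=L^2(\mathcal M)\ominus L^2(M).
\]
Let $\mathcal H$ be the Hilbert space ultraproduct of the spaces $L^2(B_n\rtimes G)$. The algebra $\ell^\infty(G)$ acts on $\mathcal H$ by Fourier multipliers, and $G\times G$ acts by $\sigma(k,h)\xi=u_k\xi u_h^*$. Let $\mathcal C\subset B(\mathcal H)$ be the C$^*$-algebra generated by the left and right multiplications by bounded sequences in $\prod_nB_n$. It commutes with $\ell^\infty(G)$.

The subspace $\mathcal H_\infty$ of vectors annihilated by $c_0(G)$ is invariant under these actions, contains $H$, and carries a representation of $C(\beta G\setminus G)$. By (F2), there are almost equivariant continuous maps $\beta G\setminus G\to\Prob(G\times G)$. If $(f_s)_{s\in G\times G}$ are the coordinates of such a map, then $\xi\mapsto\sum_sf_s^{1/2}\xi\otimes\delta_s$ is an isometry from $\mathcal H_\infty$ to $\mathcal H_\infty\otimes\ell^2(G\times G)$. It commutes with $\mathcal C$ and almost intertwines $\sigma$ with $\sigma\otimes\lambda$. Hence, on $\mathcal H_\infty$,
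\begin{equation}\label{tempered}
\Big\|\sum_sx_s\sigma(s)\Big\|\le\Big\|\sum_sx_s\sigma(s)\otimes\lambda(s)\Big\|
\end{equation}
for all finite sums with $x_s\in\mathcal C$.

\emph{Proof of (3).} Take $B_n=A$ and put $C=\ell^\infty(\mathbb N,A)$. The algebra $\mathcal A=C\rtimes_rG$ is exact, since $C$ is abelian and $G$ is exact. Moreover, $\mathcal A\otimes_{\min}\mathcal A^\op=(C\otimes C)\rtimes_r(G\times G)$. By \eqref{tempered} and Fell's absorption principle, the representation of $\mathcal A\odot\mathcal A^\op$ on $H$ is min-continuous. Applying (F3) twice, so is the representation of $M\odot M^\op$.

Let $Q$ be as in (3) and let $x\in Q'\cap p\mathcal Mp$. The vector $\xi=x-E_M(x)\in pHp$ is $Q$-central. Thus $\tau'(a)=\langle a\xi,\xi\rangle$ is a normal trace on $Q$ for which $a\otimes b^\op\mapsto\tau'(ab)$ is min-continuous. By (F4), its support cuts out an amenable direct summand of $Q$. Hence $\xi=0$.

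\emph{Proof of (2).} Suppose that the definition fails for some $E$, $m$ and $\eps$. Taking $F=\ell^2(R_n)$ and $\delta=1/n$, we obtain counterexamples $d_n$, $u_{i,n}$, $w_n$. Let $B_n=\M_{d_n}$ with the trivial action. Then $w=(w_n)$ is a unit vector in $H$.

In this case $\mathcal C$ commutes with $\sigma$, and it is faithfully represented on the Hilbert space ultraproduct $\mathcal L$ of the spaces $L^2(\M_{d_n})$. By \eqref{tempered} and Fell's absorption principle, the representation of $\mathcal C\odot C_r^*(G)\odot C_r^*(G)^\op$ on $H$ is min-continuous. Applying (F3) twice, so is that of $\mathcal C\odot L(G)\odot L(G)^\op$.

Since $E$ is finite dimensional, conjugation by $(u_{i,n})_n$ defines a unitary $U_i$ in this last algebraic tensor product. We have $U_iw=w$, so $1+\sum_iU_i$ has norm $m+1$ on $\mathcal L\otimes\ell^2(G)\otimes\ell^2(G)$. Hence there is a unit vector $\xi$ in this space with $\|U_i\xi-\xi\|<\eps$ for all $i$. By density, we may take $\xi\in\mathcal L\otimes\ell^2(R)\otimes\ell^2(R)$ with $R$ finite.

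Represent $\xi$ by unit vectors $\xi_n\in L^2(\M_{d_n})\otimes\ell^2(R)\otimes\ell^2(R)$. For $\omega$-almost every $n$ we have $R\subset R_n$ and $\|u_{i,n}\xi_n-\xi_nu_{i,n}\|<\eps$ for all $i$. This contradicts the choice of $u_{i,n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{forward}, (1) implies (2) and (3). Assume that $G$ is not bi-exact, and take $m$, $K$, $\rho$ and $W_n$ from Proposition \ref{ladders}. We may assume that $\rho>0$.

\emph{Condition (2) fails.} Enumerate the fiber of $W_n$ over $e$ as $z_1,\dots,z_d$, and identify $\ell^2(W_n)$ with $\mathbb C^d\otimes\ell^2(G)$ by $z_jg\leftrightarrow(j,g)$. If $c_iz_j=z_{j'}k$, then $c_i$ sends $(j,g)$ to $(j',kg)$. So $c_1,\dots,c_m$ become unitaries $u_1,\dots,u_m\in\M_d\otimes E$, where $E\subset L(G)$ is the span of $K$. They commute with the unitary $w_n\in\M_d\otimes L(G)$ given by $c_0$, whose Fourier support is disjoint from $R_n$.

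Let $\eps=(1-\rho)/4$, and suppose that $F$ and $\delta$ are as in the definition of complete solidity. Choose a finite set $R$ with $\|(1-p_{\ell^2(R)})p_F\|\le\eps$. For large $n$ we have $\|(1\otimes p_F)w_n\|_2<\delta$ and $\|P_RT_nP_R\|\le\rho$. Let $\xi$ be the unit vector provided by the definition.

We can write the bimodule as $\ell^2(W_n)\otimes\mathcal K$, with left multiplications acting on the first factor and right multiplications on the second. Put $\varphi(z)=\|\xi(z)\|_{\mathcal K}$. Then $\varphi\in\ell^2(W_n)$ is a unit vector with $\|c_i\varphi-\varphi\|\le\|u_i\xi-\xi u_i\|<\eps$ and $\|\varphi-P_R\varphi\|\le\eps$. It follows that
\[
1-\eps\le\langle T_n\varphi,\varphi\rangle\le\rho+2\eps,
\]
which contradicts the choice of $\eps$.

\emph{Condition (3) fails.} In case (a) of Proposition \ref{ladders}, we apply Proposition \ref{poisson} to the ladders $W_n$ themselves. The integral in (i) vanishes. With $R=(K\cup\{e\})^r$, the sum in (ii) is at most
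\[
m^r\langle T_n^r1_{W_e},1_{W_e}\rangle=m^r\langle(P_RT_nP_R)^r1_{W_e},1_{W_e}\rangle\le(m\rho)^r
\]
for large $n$.

In case (b), we apply it to the ladders $W_n^{(t)}$, whose steps lie in $K^t$. Since $\Lambda$ acts freely, (ii) holds with $\rho$ replaced by $2\sqrt2/3$, the spectral radius of the simple random walk on the $3$-regular tree. So we may take $\delta=1/200$. No rung is trivial, and thus \eqref{collision}, with $D=W_e$ and $D'\in\{W_e,c_0W_e\}$, bounds the integral in (i) by
\[
2\sum_{r\ge1}3\cdot2^{r-1}\rho^{tr}.
\]
This is at most $\delta$ for a large $t$ that does not depend on $n$.
\end{proof}

\section{Solidity without Uniformity}

\subsection{Semihyperbolic groups}

We first record the obstruction coming from $\F_2\times\Z$, which is valid for every countable group.

\begin{lemma}\label{obstruction}
If $\F_2\times\Z$ is a measure equivalence subgroup of $G$, then there is a free ergodic p.m.p.\ action $G\ca X$ such that $L^\infty(X)\rtimes G$ is not solid relative to $L^\infty(X)$.
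\end{lemma}

\begin{proof}
Put $\Delta=\F_2\times\Z$ and let $(\Sigma,\nu)$ be a coupling, with $G$ acting on the right. Passing to an ergodic component, we may assume that $\Delta\times G$ acts ergodically. Let $\Sigma_e$ be a fundamental domain for $G$, and define $\pi:\Sigma\to G$ by $z\in\Sigma_e\pi(z)$.

If $\Sigma/\Delta$ has finite measure, let $X_1$ be this space with the normalized measure. Otherwise, replace $\Sigma$ by $\Sigma\times[0,1]$ and let $X_1$ be the Poisson suspension of $\Sigma/\Delta$. The suspension is ergodic, because $\Sigma/\Delta$ has no invariant set of finite positive measure. In both cases, $G$ acts freely and ergodically on $X=X_1\times[0,1]^G$. Each $x\in X$ equivariantly determines a $\Delta$-invariant countable set $\Sigma(x)\subset\Sigma$, whose intensity is a positive multiple of $\nu$. Put $N=L^\infty(X)\rtimes G$.

The set $\widetilde X=\{(x,z):z\in\Sigma(x)\cap\Sigma_e\}$ can be identified with a subset of $X\times\mathbb N$ of finite positive measure. Let $q\in N\,\overline\otimes\,B(\ell^2)$ be the corresponding projection. The formula
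\[
\gamma(x,z)=(g\cdot x,(\gamma z)g^{-1}),\qquad g=\pi(\gamma z),
\]
defines an action of $\Delta$ on $\widetilde X$ inside the amplified orbit relation. It gives a representation of $\Delta$ by unitaries $v_\gamma\in q(N\,\overline\otimes\,B(\ell^2))q$.

Since $\Delta$ acts freely on $\Sigma$, the unitary $v_\gamma$ has trace zero for $\gamma\ne1$. So these unitaries generate a copy of $L(\Delta)$. The squared $L^2$-norm of the Fourier coefficient of $v_\gamma$ at $g$ is proportional to $\nu(\gamma\Sigma_e\cap\Sigma_eg)$. This tends to $0$ as $\gamma\to\infty$, because $\Delta$ has a fundamental domain.

For a large integer $k$, choose a projection $q_0\in L(\Z)$ of trace $1/k$ in $N\,\overline\otimes\,B(\ell^2)$. As $N$ is a factor, there are partial isometries $s_1,\dots,s_k$ with $s_i^*s_i=q_0$ and $\sum_is_is_i^*=1\otimes e_{11}$. Since $q_0$ is central in $L(\Delta)$, the map $\theta(a)=\sum_is_ias_i^*$ is a normal unital $*$-homomorphism $L(\Delta)\to N$. The Fourier coefficients of $\theta(v_\gamma)$ still tend to $0$, and $\theta(L(\Z))$ commutes with the nonamenable factor $\theta(L(\F_2))$.
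\end{proof}

We use the right invariant word metric $d(a,b)=|ab^{-1}|$. Semihyperbolicity \cite{AB95} provides a constant $C\ge1$ and paths $\sigma_{a,b}:\{0,1,2,\dots\}\to G$, for $a,b\in G$, with the following properties.
\begin{itemize}
\item $\sigma_{ag,bg}(j)=\sigma_{a,b}(j)g$.
\item $\sigma_{a,b}(0)=a$, the path is equal to $b$ from some time $t_{a,b}$ on, and for $j,j'\le t_{a,b}$ we have
\[
|j-j'|/C-C\le d(\sigma_{a,b}(j),\sigma_{a,b}(j'))\le C|j-j'| .
\]
\item $d(\sigma_{a,b}(j),\sigma_{a',b'}(j))\le C\max\{d(a,a'),d(b,b')\}$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{B}]
The implication (1)$\Rightarrow$(2) is Ozawa's theorem \cite{Oz06}, and it is also contained in Theorem \ref{A}. The implication (2)$\Rightarrow$(3) is Lemma \ref{obstruction}. It remains to assume that $G$ does not have property (S) and to construct a coupling with $\F_2\times\Z$.

Take ladders $W_n$ as in Proposition \ref{ladders}(b). Choose integers $J_n\to\infty$ such that every rung of $W_n$ has length at least $CJ_n$. For $0\le j\le J_n$ and $z\in W_n$, put
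\[
\pi_j(z)=\sigma_{\pi(z),\pi(c_0z)}(j).
\]
Each $\pi_j$ is $G$-equivariant, so $\pi_j^{-1}(e)$ has measure $1$. Since $J_n\le t_{\pi(z),\pi(c_0z)}$, the path $j\mapsto\pi_j(z)$ satisfies the quasi-geodesic estimate above. Let $\kappa\ge1$ bound the lengths of the elements of $K$. As $c_0$ commutes with $c_i$, we have $d(\pi_j(c_iz),\pi_j(z))\le C\kappa$ for $i\ge1$.

Fix $t$ with $2\rho^t<1$, and put $D=C\kappa t$ and $\Delta=\Lambda\times\Z$. Let $\Omega$ be the compact space of maps $\Psi:\Delta\to G$ with $\Psi(1)=e$ and $d(\Psi(a\gamma),\Psi(\gamma))\le D$ for all $\gamma$ and all standard generators $a$. The group $\Delta$ acts continuously on $\Omega$ by
\[
(\gamma\Psi)(\gamma')=\Psi(\gamma'\gamma)\Psi(\gamma)^{-1}.
\]
Choose $\phi$ at random from the probability space $W_n^{(t)}/G$, and choose $j\in\{0,\dots,J_n\}$ uniformly and independently. Define a random point of $\Omega$ by
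\[
\Psi_n(\lambda,l)=\pi_{j+l}(\phi(\lambda))\,\pi_j(\phi(1))^{-1},
\]
where $j+l$ is replaced by the nearest point of $[0,J_n]$. The law of $\Psi_n$ is $\Lambda$-invariant. Since $J_n\to\infty$, it is asymptotically $\Z$-invariant on cylinder sets. So any weak$^*$ cluster point $\mathbb P$ of these laws is $\Delta$-invariant.

Fix $(\lambda,l)$ and condition on a value of $j$ with $0\le j+l\le J_n$. By \eqref{collision}, the event $\Psi_n(\lambda,l)=e$ has probability at most $\rho^{t|\lambda|}$. It also forces
\[
|l|/C-C\le d\big(\pi_{j+l}(\phi(1)),\pi_j(\phi(1))\big)=d\big(\pi_{j+l}(\phi(1)),\pi_{j+l}(\phi(\lambda))\big)\le D|\lambda| .
\]
The excluded values of $j$ have probability tending to $0$, and the events in question are clopen. Hence
\[
\sum_{\gamma\in\Delta}\mathbb P\{\Psi(\gamma)=e\}\le\sum_{\lambda\in\Lambda}\big(2C(D|\lambda|+C)+1\big)\rho^{t|\lambda|}<\infty .
\]
So $\Psi^{-1}(e)$ is almost surely finite. By invariance, every fiber of $\Psi$ is almost surely finite.

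Let $\Sigma=\Omega\times[0,1]^\Delta\times G$, with $G$ acting by right multiplication and $\Delta$ acting by $\gamma(\Psi,y,g)=(\gamma\Psi,\gamma y,\Psi(\gamma)g)$. These actions commute, preserve the measure and are essentially free, and $G$ has a fundamental domain of measure $1$. Almost every $\Delta$-orbit meets each translate of this domain in a finite set, so $\Delta$ has a fundamental domain as well. Thus $\Delta$ is a measure equivalence subgroup of $G$, and so is its subgroup $\F_2\times\Z$.
\end{proof}

\subsection{A generalized wreath product}

We finish with the example showing that relative solidity of all crossed products does not imply bi-exactness in general.

\begin{proof}[Proof of Theorem \ref{C}]
Put $I=\F/H$ and $B=(\Z/2\Z)^{(I)}$. We write elements of $G$ as $g=x\gamma$ with $x\in B$ and $\gamma\in\F$, call the points of $\supp x$ the \emph{lamps} of $g$, and set $\ell(g)=|\supp x|+|\gamma|$. Let $A=L^\infty(X)$ and $N=A\rtimes G$. For $v\in N$ and $U\subset G$, let $v|_U\in L^2(N)$ be the part of the Fourier series of $v$ supported on $U$.

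Suppose that $P\subset N$ contains unitaries $w_n$ whose Fourier coefficients tend to $0$, and that $Q=P'\cap N$ is not amenable. Choose a nonzero central projection $q\in Q$ such that $Qq$ has no amenable direct summand. The Fourier coefficients of $v_n=w_nq$ also tend to $0$.

\emph{Step 1. We have}
\begin{equation}\label{tight}
\lim_{s\to\infty}\ \sup\big\{\|v|_{\{\ell>s\}}\|_2:v\in Pq,\ \|v\|\le1\big\}=0 .
\end{equation}

Let $J$ be the disjoint union of $I$ and the set of edges of the Cayley tree of $\F$. We define an affine isometric action of $G$ on $\ell^2_{\mathbb R}(J)$. On $\ell^2_{\mathbb R}(I)$, the group $\F$ permutes the coordinates and the lamp at $i$ acts by $\xi_i\mapsto1-\xi_i$. On the remaining coordinates we use the usual affine action of $\F$ coming from its tree. The linear part consists of signed permutations. The cocycle $b(g)$ has exactly $\ell(g)$ nonzero coordinates, each equal to $\pm1$.

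Let $G\ca Y=\mathbb R^J$ be the Gaussian action of the linear part, and put $\widetilde N=(A\,\overline\otimes\,L^\infty(Y))\rtimes G$. As in \cite{PS12,Si11}, the formula $\alpha_t(au_g)=a\,e^{it\langle b(g),\cdot\rangle}u_g$ defines trace preserving $*$-homomorphisms $N\to\widetilde N$. They converge pointwise in $\|\cdot\|_2$ to the inclusion as $t\to0$.

Let $\mathcal K\subset L^2(Y)$ be the closed span of the products of Hermite polynomials that involve at least two coordinates. Since $H$ is malnormal and $\F$ is torsion free, no nontrivial element of $\F$ preserves a finite subset of $J$ with at least two points. So the representation of $G$ on $\mathcal K$ is a direct sum of representations induced from characters of the abelian group $B$. In particular, it is weakly contained in the regular representation. As $A$ is abelian, the $N$-bimodule $L^2(A)\otimes\mathcal K\otimes\ell^2(G)\subset L^2(\widetilde N)$ is therefore weakly contained in the coarse bimodule. Let $p_{\mathcal K}$ be the projection onto it.

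We claim that $\|p_{\mathcal K}\alpha_t(v)\|_2\to0$ as $t\to0$, uniformly on the unit ball of $Pq$. Otherwise, there are $t_j\to0$ and contractions $y_j\in Pq$ such that the vectors $\xi_j=p_{\mathcal K}\alpha_{t_j}(y_j)$ stay away from $0$. For $a\in Q$ they satisfy
\[
\|a\xi_j\|\le\|a\|_2,\qquad\|a\xi_j-\xi_ja\|\to0,\qquad\|q\xi_j-\xi_j\|\to0 .
\]
Then $\tau'(a)=\lim_\omega\langle a\xi_j,\xi_j\rangle$ is a nonzero normal trace on $Qq$ for which $a\otimes b^\op\mapsto\tau'(ab)$ is min-continuous. By (F4), this contradicts the choice of $q$.

The component of $e^{it\langle b(g),\cdot\rangle}$ orthogonal to $\mathcal K$ has squared norm at most $(1+\ell(g))e^{-(\ell(g)-1)t^2}$. So for each $t>0$ there is $s$ such that $\|v|_{\{\ell>s\}}\|_2\le2\|p_{\mathcal K}\alpha_t(v)\|_2$ for all $v\in N$. Together with the claim, this proves \eqref{tight}.

\emph{Step 2. A suitable product of the unitaries $v_n$ violates \eqref{tight}.}

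Let $\eps=\|q\|_2/4$. Choose $k$ such that $\|v|_{\{\ell\ge k\}}\|_2\le\eps$ on the unit ball of $Pq$. The group $\F$ has finitely supported, completely contractive Herz--Schur multipliers converging pointwise to $1$ \cite{DCH85}, and these act on $N=(A\rtimes B)\rtimes\F$. By \eqref{tight}, one of them, say $\chi$, satisfies $\|\chi(v)-v\|_2\le\eps/k$ on the unit ball of $Pq$. Let $\chi$ be supported in the ball of radius $r$ of $\F$, and let $\beta$ be the cardinality of this ball. Fix $\eta>0$ with $5k\eta(2\beta)^k\le\eps$.

Choose $s$ with $\|v_n|_{\{\ell>s\}}\|_2\le\eta$ for all $n$. Passing to a subsequence, we may assume that the limits
\[
p_i=\lim_n\|v_n|_{\{x\gamma\,:\,i\in\supp x,\ \ell(x\gamma)\le s\}}\|_2^2\qquad(i\in I)
\]
exist. Since $\sum_ip_i\le s$, there is a finite set $D_0\subset I$ with $\sum_{i\notin D_0}p_i<\eta^2$. For every finite $D\supset D_0$ and all large $n$, the following two statements then hold.
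\begin{itemize}
\item The part of $v_n$ having a lamp in $D\setminus D_0$ has $L^2$-norm less than $2\eta$.
\item The part of $v_n$ having no lamp outside $D$ has $L^2$-norm less than $2\eta$.
\end{itemize}
The second holds because only finitely many $g$ with $\ell(g)\le s$ have all their lamps in $D$.

We now choose indices $n_1,\dots,n_k$ and finite sets $D_1,\dots,D_k$ inductively. At stage $j$, let $D$ be the $2kr$-neighborhood of $D_0\cup\dots\cup D_{j-1}$ in the Schreier graph of $I$. Take $n_j$ such that both statements hold. Then take a finite set $D_j\subset I\setminus D$ such that the part of $v_{n_j}$ having a lamp outside $D\cup D_j$ has $L^2$-norm less than $\eta$. The sets $D_0,\dots,D_k$ are at mutual distance greater than $2kr$, and
\[
\|v_{n_j}-v_{n_j}|_{U_j}\|_2<5\eta,\qquad\text{where } U_j=\{x\gamma:\supp x\subset D_0\cup D_j,\ \supp x\not\subset D_0\}.
\]

Put $y_j=\chi(v_{n_j})|_{U_j}$. On each of the $\beta$ coefficients of $\chi(v_{n_j})$ in $A\rtimes B$, this truncation is a difference of two conditional expectations. So $\|y_j\|\le2\beta$, and also $\|y_j-\chi(v_{n_j})\|_2<5\eta$. Hence the unitary $v=v_{n_1}\cdots v_{n_k}$ of $Pq$ satisfies
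\[
\|v-y_1\cdots y_k\|_2\le\eps+5k\eta(2\beta)^k\le2\eps .
\]

Every element in the Fourier support of $y_1\cdots y_k$ is a product of elements $x_j\gamma_j\in U_j$ with $|\gamma_j|\le r$. Its lamp configuration is $\sum_j\gamma_1\cdots\gamma_{j-1}x_j$. Each $x_j$ has a lamp in $D_j$, and all lamps are moved by at most $kr$. So these $k$ lamps remain distinct and none of them is cancelled. Thus $y_1\cdots y_k$ is supported on $\{\ell\ge k\}$, and $\|v|_{\{\ell<k\}}\|_2\le2\eps$. It follows that $\|q\|_2=\|v\|_2\le3\eps$, a contradiction. This proves that $N$ is solid relative to $A$.

Finally, if $\F$ is nonabelian, then by \cite[Theorem 1.1]{Wa26} the malnormal subgroup $H$ can be chosen so that the finitely generated exact group $G$ is not bi-exact. By what we have proved and Lemma \ref{obstruction}, this group satisfies (2) and (3) of Theorem \ref{B}.
\end{proof}

\end{document}
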